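\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{convention}[equation]{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Cir}{\mathbb{P}_0}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\db}{\mathbf{d}}
\newcommand{\tb}{\underline{\tau}}
\newcommand{\phie}{\phi_{even}}
\newcommand{\negl}{O(N^{-\infty})}
\DeclareMathOperator{\sech}{sech}
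\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title[Areas of doublings]{The areas of the minimal surfaces in the round three-sphere\\ which double the equatorial two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $k_+,k_-\ge0$, not both zero, and all large $m$, we construct a closed embedded minimal surface in $\Sph^3$ resembling two copies of the equatorial two-sphere, joined by $m$ catenoidal bridges near the equator circle and $k_\pm$ bridges near the poles. The case $k_+=k_-=1$ is due to Kapouleas. We also prove a converse, which assumes no symmetry other than the one exchanging the two copies. It follows that the areas of minimal doublings are quantized: as the genus $\gamma$ tends to infinity, the limit points of $\gamma^{-1}\log^2(8\pi-\mathrm{Area})$ are exactly $0,1,2,\dots,\infty$. We show further that the limit points of $\gamma^{-1}|\log(8\pi-\mathrm{Area})|$ form the interval $[0,1/2]$.
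\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The general framework}
This article concerns closed minimal surfaces of area below $8\pi$ in the round three-sphere $\Sph^3$. With their classification in view, Kapouleas \cite{K} introduced linearized doubling (LD) and used it to join two copies of the equatorial two-sphere $\Sph^2$ by small catenoidal bridges in two ways. In \cite[Theorem 7.1]{K} there are $m$ bridges on each of two parallel circles. In \cite[Theorem 7.3]{K} there are $m$ bridges on the equator circle and one at each pole. Both constructions impose a symmetry group of order $8m$, and in both the area tends to $8\pi$ as $m\to\infty$.

Kapouleas and McGrath extended the method to any number of parallel circles \cite{KM2}. They then treated general base surfaces and computed the leading term of the area \cite{KM}. Chu and Stern \cite{CS} identified the matching conditions of the method with the critical point equations of a Coulomb-type energy, and doubled surfaces of index one in generic metrics. Karpukhin, Kusner, McGrath, and Stern \cite{KKMS} obtained doublings of $\Sph^2$ of every genus $\gamma$, with prescribed reflection symmetries, by maximizing eigenvalues. Their areas were estimated by Karpukhin, McGrath, and Stern \cite{KMS}. For the surfaces of Scherk type the deficit $8\pi-\mathrm{Area}$ has order $1/\gamma$, as it does for the Lawson surfaces $\xi_{\gamma,1}$ \cite{HHT}, which have least area when $\gamma$ is large \cite{W}. For the others it lies between $e^{-C\gamma}$ and $e^{-c\sqrt\gamma}$. It is also noted in \cite{KMS} that the deficit of the equator-poles surface of \cite{K} has order $\sqrt\gamma\,e^{-\sqrt{2\gamma}}$.

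These estimates concern particular families. Here we consider all \emph{minimal doublings}, by which we mean closed embedded minimal surfaces $M$ that are symmetric under reflection through $\Sph^2$ and whose halves are graphs (see \ref{Ddoubling}). We write
$$
\Dcal(M):=-\log(8\pi-|M|),
$$
and we prove three theorems.

The first (see \ref{Texist}) generalizes the equator-poles theorem. For all $k_+,k_-\ge0$ with $k:=k_++k_-\ge1$, and for every large genus, there is a minimal doubling with $k_\pm$ bridges near the two poles and all other bridges near the equator circle. It has $\Dcal=\sqrt{k\gamma}+O(\log\gamma)$. As soon as a pole carries two bridges, the rotational symmetry used in \cite{K,KM2} is not available. The symmetry classes in \cite{KKMS} are compatible with the cases $k=1$ and $k_+=k_-$, but the position of the bridges and the constant in the exponent are not determined there or in \cite{KMS}.

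The second (see \ref{Tconverse}) is a converse. Every minimal doubling with $(\log\gamma)^{25}\le\Dcal=o(\gamma)$ has almost all of its bridges equidistributed along a great circle. It has a number $k\ge1$ of further bridges, which concentrate at the poles of that circle, and $\Dcal=(1+o(1))\sqrt{k\gamma}$.

The third (see \ref{Tspectrum}) describes the possible areas. For large $\gamma$, the values of $\Dcal$ which exceed $(\log\gamma)^{25}$ are, up to factors $1+o(1)$, exactly
$$
\sqrt{\gamma},\quad\sqrt{2\gamma},\quad\sqrt{3\gamma},\quad\dots,\quad\gamma/2 .
$$
The equator-poles surface of \cite{K} therefore occupies the second of a discrete sequence of levels.

These results fall short of a classification in three ways. We assume that $M$ is a doubling in the above sense. We do not describe the doublings with $\Dcal<(\log\gamma)^{25}$, a range which contains the Lawson surfaces (compare \cite[Conjecture 1.8]{KMS}). Finally, we do not prove uniqueness for given $k_\pm$.

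\subsection*{Outline of the approach}
For the construction we use the LD solutions of \cite{K} and the energy of \cite{CS}. The gluing theorems of \cite{KM,CS} require nondegeneracy, which we cannot verify because a polar cluster can rotate almost freely. We therefore prove a gluing statement in which minimal doublings arise from critical points of a small perturbation of the energy, degenerate or not. The bridges near the circle are then eliminated by Fourier analysis. What remains is close to the energy of point vortices in the plane, which we maximize.

For the converse we cannot assume that the bridges are catenoidal, or separated, or of comparable sizes. Our main tool is a divergence-free tensor on $\Sph^2$ attached to any minimal doubling. It shows that the bridges repel each other. Together with the isoperimetric inequality it also shows that an isolated group of bridges is a single bridge, a quantitative form for doublings of Schoen's characterization of the catenoid \cite{Sc}. Finally it gives an approximate equation for the \emph{square} of the height, in which the curve occupied by the bridges does not appear. We linearize this equation, in the spirit of Simon's blow-up at cylindrical cones \cite{Si}. The solvability condition of the limit problem relates the size of the bridges on the circle to the number of bridges at the poles. The use of a stress tensor to pass to the limit follows the theory of Ginzburg--Landau vortices \cite{SS}.

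\subsection*{Organization of the presentation}
Section 2 contains the basic identities and estimates for minimal doublings. In sections 3 and 4 we prove the gluing statement, and in section 5 we find the LD solutions to which it is applied. Sections 6 and 7, which are independent of sections 3--5, contain the analysis needed for the converse. The main theorems are stated and proved in section 8.

\subsection*{General notation and conventions}
We identify $\Sph^2=\Sph^3\cap\{x_4=0\}$ with the unit sphere in $\R^3$. Its metric is $g$, its equator circle is $\Cir=\{x_3=0\}$, and its poles are $P_\pm$. We write $\db_p$ for the distance from $p$ and $D_p(R)$ for the disc of center $p$ and radius $R$. Given points $p_1,\dots,p_N$ we set $\db_i:=\db_{p_i}$ and $\db:=\min_i\db_i$. Area is denoted by $|\cdot|$, and $C,c$ are positive constants which may change from line to line.

\section{Elementary geometry and notation}

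\subsection*{The linearized equation}
We assign coordinates $(x,z)\in\Sph^2\times\R$ to the point $(x\sech z,\tanh z)$ of $\Sph^3$. The metric is $\sech^2z\,(g+dz^2)$, and the graph $z=u(x)$ has area
\begin{equation}\label{Earea}
\int(1-h^2)W,\qquad h:=\tanh u,\quad W:=\sqrt{1+|du|^2}.
\end{equation}
The Jacobi operator of $\Sph^2$ is $\Lcal:=\Delta+2$. Its kernel consists of the linear functions, and $\Pi$ denotes the $L^2$ projection onto them. By direct calculation $\Lcal(x\cdot p\,\log|x-p|+\frac12)=2\pi\delta_p-\frac32x\cdot p$. Hence for a suitable constant $c_0$,
\begin{equation}\label{EG}
G(x,p):=x\cdot p\,\log|x-p|+\tfrac12+c_0\,x\cdot p
\quad\text{satisfies}\quad(\Lcal-\Pi)G(\cdot,p)=2\pi\delta_p .
\end{equation}
We set $G(p,p):=\frac12+c_0$. With $\phie:=1-x_3\artanh x_3$ we have also
$$
\Lcal\phie=2\pi(\delta_{P_+}+\delta_{P_-}),\qquad \Lcal|x_3|=2\,ds|_{\Cir}.
$$

For a function $f$ we define the trace-free symmetric tensors
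$$
S(f):=df\otimes df-\tfrac12|df|^2g,\qquad
\Bcal f:=-2\nabla^2H+(\Delta H)g,\quad\text{where }\Lcal H=f-\Pi f .
$$
We normalize the norm of such tensors so that $|S(f)|=|df|^2$. The operator $\Bcal$ is pseudodifferential of order zero. Its kernel is $O(|x-y|^{-2})$, and it is bounded on $L^p$, $W^{1,p}$, and $C^{1/2}$ for $1<p<\infty$. We have
$$
\dv S(f)=\Delta f\,df,\qquad \dv\Bcal f=-d(f-\Pi f).
$$
Since $\Sph^2$ has no holomorphic quadratic differentials, a trace-free symmetric tensor with divergence $-df$ equals $\Bcal f$. Testing with conformal fields shows that $\Pi f=0$ in that case. In particular $S(\ell)=\Bcal(\ell^2)$ for linear $\ell$.

\subsection*{Minimal doublings}
\begin{definition}\label{Ddoubling}
A \emph{minimal doubling} is a closed connected embedded minimal surface $M\ne\Sph^2$ in $\Sph^3$ which is invariant under $x_4\mapsto-x_4$, and such that $M\cap\{x_4>0\}$ is the graph of a smooth function $u$ on a domain $\Omega\subset\Sph^2$. We write $\Sigma:=M\cap\{x_4\ge0\}$.
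\end{definition}

Such an $M$ meets $\Sph^2$ orthogonally. If its genus is $\gamma$, then $K:=\Sph^2\setminus\Omega$ consists of $N=\gamma+1$ disjoint closed topological discs $K_i$. We call them the \emph{holes}, and their boundaries the \emph{waists}. We extend $u$ by zero to $K$, choose points $p_i\in K_i$, and set
$$
\tau_i:=\frac{\mathrm{length}(\partial K_i)}{2\pi},\qquad A:=\frac12\sum_i\tau_i,\qquad t_i:=\frac{\tau_i}A,\qquad\Lambda:=\log\frac1A .
$$
Thus $\sum t_i=2$. Integrating $\Delta_\Sigma h=-2h$ against $1$ and against $h$ gives
\begin{equation}\label{Eint}
\int_\Sigma h=2\pi A,\qquad \int_\Omega(1-h^2)^2(W-W^{-1})=2\int_\Sigma h^2 .
\end{equation}
On $\Omega$ we define
$$
T:=(1-h^2)\,(Wg-W^{-1}du\otimes du),\qquad q:=(1-h^2)(W+W^{-1}-2),
$$
and we extend both by zero. Then $T\ge0$, and we have
$$
f_M:=1-\tfrac12\tr T=h^2+1_K-\tfrac12q,\qquad \det(T-g)=1_K+h^4-q .
$$

\begin{lemma}\label{Lcons}
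The following hold on $\Sph^2$.
\newline (i). $\dv\big((1-h^2)W^{-1}du\big)+2h(1-h^2)W=ds|_{\partial K}$.
\newline (ii). $\dv T=0$, $\ \Pi f_M=0$, and $(1-h^2)W^{-1}S(u)=\Bcal f_M$.
\newline (iii). If $B=D_p(R)$ has unit normal $n$ and $\partial B\subset\Omega$, then
$$
\sin R\int_{\partial B}(T-g)(n,n)=-2\int_Bf_M\;x\cdot p,\qquad
\Big|\int_B\det(T-g)\;x\cdot p\,\Big|\le C\Big(\int_{\partial B}|T-g|\Big)^2 .
$$
\end{lemma}

\begin{proof}
(i) is the minimal surface equation, together with the fact that the conormal is vertical along the waists. Moving $M$ by a vector field $\Xi$ of $\Sph^2$, with $z$ fixed, changes its area at the rate $2\int\langle T,\nabla\Xi\rangle$. Hence $\dv T=0$. The trace-free part of $T$ is $-(1-h^2)W^{-1}S(u)$, and (ii) follows. The identity in (iii) is the divergence theorem for $\Xi=-\nabla(x\cdot p)$.

The cofactor tensor of $T$ can be viewed as an $\R^3$-valued one-form. On $\Sigma$ it equals $\pm\mathbf x\times*d\mathbf x$, where $\mathbf x=(x_1,x_2,x_3)$, so it is closed and vanishes along the waists. The cofactor tensor of $T-g$ is therefore $dY$ for a continuous map $Y:\Sph^2\to\R^3$ which is smooth on $\Sigma$ and on each hole. Stokes' theorem gives $\int_B\det(T-g)\,x=\frac12\int_{\partial B}Y\times dY$, and this implies the inequality.
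\end{proof}

\begin{lemma}\label{Larea}
We have $|M|<8\pi$ and $A^2\le CN(8\pi-|M|)$. If $A$ is small, then also
$$
\max u\le CA,\qquad |K|+\int_\Omega(W-W^{-1})\le CA^2,\qquad 8\pi-|M|\le CA^2,
$$
and $|\nabla^ju|\le C_jA\,\db^{-j}$ where $\db\ge CA$. In particular $\Dcal(M)=2\Lambda+O(\log 2N)$ in this case.
\end{lemma}

\begin{proof}
By \cite[Remark 1.6 and Theorem 1.9]{KMS}, a genus zero free boundary minimal surface $\Sigma$ embedded in the hemisphere by first eigenfunctions satisfies $|\Sigma|<4\pi$ and
$$
\int_\Sigma\mathrm{dist}(\cdot,\Sph^2)\le C(1+|\chi(\Sigma)|)^{1/2}(4\pi-|\Sigma|)^{1/2}.
$$
In view of \eqref{Eint}, the first two claims follow once we check the eigenvalue hypothesis. The first Dirichlet eigenvalue of $\Sigma$ is $2$ because $h>0$. For the Neumann problem let $f\in C^\infty(\Sph^2)$ and $F:=f\sqrt{1-h^2}$. Since $\Delta_\Sigma\mathbf x=-2\mathbf x$, integration by parts gives
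$$
\int_\Sigma|\nabla F|^2-2F^2=\int_{\Sph^2}T(df,df)-f^2\tr T .
$$
Suppose for a moment that $T$ is smooth and positive definite. Being divergence-free, it is the cofactor tensor of $\nabla^2H+Hg$, where $H$ is the support function of a convex body. Minkowski's inequality for mixed volumes, $V(f,1,H)^2\ge V(f,f,H)V(1,1,H)$ \cite[Chapter 7]{Sch}, then shows that the right side is nonnegative whenever $\int f\tr T=0$. The same follows for our $T$ by adding a small multiple of $g$ and averaging over rotations near the identity. The functions $F$ are dense in $H^1(\Sigma)$, so the first nonzero Neumann eigenvalue is $2$.

The bound on $u$ follows from \eqref{Eint} and the mean value inequality for $|x_4|$ on $M$. Then \eqref{Eint} bounds $\int(W-W^{-1})$, and so $|\Sigma|=|\Omega|+O(A^2)$. Since $|\Sigma|\ge2\pi$, each hole is the small side of its waist, and $|K|\le CA^2$. The derivative bounds are interior estimates for minimal graphs of small height.
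\end{proof}

\begin{lemma}\label{Lstab}
Consider a sequence of minimal doublings with $N\to\infty$ and $\log N=o(\Lambda)$. For functions $f$ on $\Sph^2$ with $|f|+|df|\le C$ we have
$$
\int_{\Sph^2}2f^2-|df|^2\le\frac{2\pi+o(1)}{\Lambda}\sum_if(p_i)^2+o(N^{-1}).
$$
In particular $\Lambda\le(\frac14+o(1))N$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. Let $\chi$ vanish where $\db\le A^{1-\eta}$, equal $1$ where $\db\ge A^\eta$, and be affine in $\log\db$ in between. On its support the metric of $\Sigma$ is $g+O(A^{2\eta})$. Since the first Dirichlet eigenvalue of $\Sigma$ is $2$, testing with $\chi f$ gives the inequality with coefficient $2\pi/((1-2\eta)\Lambda)$ and error $O(NA^\eta)$. For the last claim take $f=1$.
\end{proof}

\section{Linearized doubling and the initial surfaces}

\subsection*{LD solutions and their energy}
In this section and the next two, $p_i$ and $\tau_i$ are free parameters.

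\begin{definition}\label{DH}
Let $\xi=(p,\tau,\ell)$ consist of distinct points $p_1,\dots,p_N$, positive numbers $\tau_1,\dots,\tau_N$, and a linear function $\ell$. We define
$$
\varphi:=\sum_j\tau_jG(\cdot,p_j)+\ell,\qquad \widehat\varphi_i:=\sum_j\tau_jG(p_i,p_j)+\ell(p_i),\qquad J_i^0:=\widehat\varphi_i+\tau_i\log\frac{\tau_i}2,
$$
$$
\Hcal(\xi):=\sum_{i,j}\tau_i\tau_jG(p_i,p_j)+2\sum_i\tau_i\ell(p_i)+\sum_i\tau_i^2\Big(\log\frac{\tau_i}2-\frac12\Big).
$$
\end{definition}

Up to normalization $\Hcal$ is the energy of \cite{CS}, with a multiplier $\ell$ for the kernel of $\Lcal$. We have
\begin{equation}\label{ELD}
\Lcal\varphi=2\pi\sum_i\tau_i\delta_{p_i}+\Pi\varphi-\ell,\qquad \Pi\varphi-\ell=-\tfrac32\sum_i\tau_i\,x\cdot p_i .
\end{equation}
Hence $\partial_\ell\Hcal=0$ means that $\varphi$ is an LD solution in the sense of \cite{K}. Moreover $\partial_{\tau_i}\Hcal=2J_i^0$, and $J_i^0$ is the vertical mismatch at $p_i$.

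\begin{convention}\label{Cstar}
Let $\theta>0$ be a small absolute constant and let $\tb$ be small in terms of $\theta$. We set $\delta:=\tb^\theta$ and $\rho:=\tb^{2/3}$. For $N\le1/\delta$ we let $\mathcal U$ be the set of $\xi$ with
$$
\db_i(p_j)>\delta\quad(i\ne j),\qquad \delta<\tau_i/\tb<1/\delta,\qquad\|\ell\|<\tb/\delta .
$$
We write $O_*(\tb^a)$ for a quantity bounded by $\delta^{-C}\tb^a$, with $C$ independent of $\theta$. This absorbs powers of $N$ and of $|\log\tb|$. Derivatives in $\xi$ are taken in the variables $(p,\tau/\tb,\ell/\tb)$.
\end{convention}

\subsection*{The initial surfaces and a modified area}
Fix a smooth nondecreasing $\chi_0$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Let $\chi_i:=\chi_0(\db_i/\rho)$, $\chi:=\prod_i\chi_i$, and $\kappa:=\int|d\chi_i|^2$. For $\xi\in\mathcal U$ the initial surface $\Sigma_{\xi,0}$ is the graph of the function $u^0$ which equals $\varphi$ where $\db\ge2\rho$, and
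$$
u^0:=\chi_i\varphi+(1-\chi_i)\,\tau_i\arccosh(\db_i/\tau_i)\qquad\text{where }\tau_i\le\db_i\le2\rho .
$$
In the coordinates $(\exp_{p_i}^{-1}x,z)$, the part with $\db_i\le\rho$ lies on the catenoid $(\tau_i\cosh s\,e^{\mathrm i\vartheta},\tau_is)$.

Let $\mathbf n$ be a transverse vector field along $\Sigma_{\xi,0}$ which equals $\partial_z$ outside the \emph{cores} $\{\db_i\le3\tau_i\}$. On the cores we take a fixed rotationally symmetric field on the catenoid, equal to its Euclidean unit normal for $\db_i\le2\tau_i$. We let $\Sigma_{\xi,v}$ be the surface obtained by adding $v\mathbf n$ in these coordinates. Outside the cores it is the graph of $u=u^0+v$.

All functions $v$ are taken to be even in $s$ across the waists. We let $\|v\|_j$ be the supremum, over points $x$, of the $C^{j,1/2}$ norm of $v$ on the ball of radius $\db(x)/10$ about $x$, rescaled to unit size. For a fixed even bump function $\beta(s)\ge0$ supported in $\{\cosh s<2\}$ we set
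$$
Z_i(v):=\int\beta(s)\,v\,e^{\mathrm i\vartheta}\,ds\,d\vartheta\in T_{p_i}\Sph^2 .
$$
We multiply $Z_i$ by a constant so that it takes the value $a$ on the Jacobi field of translation by $a$.

\begin{definition}\label{DF}
For a surface $\Sigma'$ near $\Sigma_{\xi,0}$, which is the graph of $u$ where $\db\ge\rho$, we define
$$
b:=\Pi(\chi u)-\ell,\qquad J_i:=\frac1\kappa\Big(\int\langle du,d\chi_i\rangle-2\pi\tau_i\Big),\qquad
\Fcal(\xi,\Sigma'):=|\Sigma'|+\frac12\|b\|^2_{L^2}-\frac\kappa2\sum_iJ_i^2 .
$$
We denote by $\Scal(\xi,v)$ the gradient of $v\mapsto\Fcal(\xi,\Sigma_{\xi,v})$ in $L^2(\Sigma_{\xi,0})$.
\end{definition}

The two added terms play the role of the substitute kernel of \cite{K}. Outside the cores, and up to terms of higher order, we have
\begin{equation}\label{ES}
\Scal=-\Lcal u+\chi b+\sum_iJ_i\Delta\chi_i .
\end{equation}
To differentiate in $\xi$ we identify nearby initial surfaces by diffeomorphisms of $\Sph^2$. On $D_{p_i}(\delta/10)$ these act by the rotation which moves $p_i$, composed with the dilation by the ratio of the values of $\tau_i$. The functionals $Z_i$ are then independent of $\xi$.

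\begin{lemma}\label{Linit}
The following hold, also after one or two differentiations in $\xi$.
\newline (i). $\|\db^2\Scal(\xi,0)\|_0=O_*(\tb^{4/3})$.
\newline (ii). $\Fcal(\xi,\Sigma_{\xi,0})=4\pi+\pi\Hcal(\xi)+O_*(\tb^{7/3})$.
\newline (iii). For $\|v\|_2\le\delta^2\tb$ and $j=1,2,3$, the $j$-th derivative of $\db^2\Scal$ in $v$ has norm $O_*(\tb^{1-j})$.
\end{lemma}

\begin{proof}
Where $\db_i\le\rho$, the ambient metric is Euclidean up to $O(\db_i^2+z^2)$. The mean curvature there is thus $O_*(1)$, which gives (i) on this region. The area of the region is
$$
\pi\rho^2+\pi\tau_i^2\log(2\rho/\tau_i)-\tfrac\pi2\tau_i^2+O_*(\tb^{7/3}).
$$
Where $\db\ge\rho$ we have $\nabla^ju^0=O_*(\tb)\db^{-j}$. By \eqref{Earea} the terms omitted in \eqref{ES} are $O_*(\tb^3)\db^{-4}$, and the area element is $1+\frac12|du^0|^2-(u^0)^2+O_*(\tb^4)\db^{-4}$. On the annulus $\rho\le\db_i\le2\rho$ we have
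$$
u^0=\varphi-(1-\chi_i)J_i^0+O_*(\tb^{5/3}).
$$
Hence $J_i=J_i^0+O_*(\tb^{5/3})$, and also $b=\Pi\varphi-\ell+O_*(\tb^{7/3})$. Now (i) follows from \eqref{ELD} and \eqref{ES}.

By \eqref{ELD} and integration by parts,
$$
\int_{\db\ge\rho}\big(\tfrac12|d\varphi|^2-\varphi^2\big)+\tfrac12\|\Pi\varphi-\ell\|^2_{L^2}
=\pi\sum_i\tau_i\big(\ell(p_i)-\widehat\varphi_i-\tau_i\log\rho\big)+O_*(\tb^{7/3}).
$$
Replacing $\varphi$ by $u^0$ adds $\sum_i(2\pi\tau_iJ_i^0+\frac\kappa2(J_i^0)^2)$, up to the same error. The quadratic part of this cancels the last term of $\Fcal$. Adding the contributions we obtain (ii).

At scale $\db$ the initial surface has bounded geometry, and the added terms in $\Fcal$ are quadratic in $v$. Thus (iii) follows by scaling. Finally, all the errors above are Taylor remainders of explicit expressions. Under our identification the catenoids only move by isometries and dilations, so differentiating these expressions in $\xi$ costs only powers of $1/\delta$.
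\end{proof}

\section{The linearized equation and the nonlinear terms}

\subsection*{The linearized equation}
Let $\Scal'$ be the derivative of $\Scal$ in $v$ at $v=0$. We identify each functional $\langle c_i,Z_i\rangle$, for $c_i\in T_{p_i}\Sph^2$, with the function which represents it.

\begin{lemma}\label{Llinear}
If $\|\db^2f\|_0\le1$, then there are unique $v$ and $c_i$ with $\Scal'v=f+\sum\langle c_i,Z_i\rangle$ and $Z_i(v)=0$ for all $i$. Moreover $\|v\|_2+\sum|c_i|=O_*(1)$.
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero. It is therefore enough to solve it, with the stated bound, up to an error $f'$ with $\|\db^2f'\|_0=O_*(\tb^{1/3})$.

\emph{Step 1: The bridges.} Let $f_1:=(1-\chi_0(\db/4\rho))f$. Where $\db_i\le2\tb^{1/3}$, the second variation of area agrees with that of the Euclidean catenoid up to a relative error $O_*(\tb^{1/3})$. In terms of the normal component of $v\mathbf n$, the latter is given by $-(\partial_s^2+\partial_\vartheta^2+2\sech^2s)$. On $L^2$ functions with zero mean on each circle this operator is Fredholm. Its kernel consists of the horizontal translations, on which $Z_i$ is an isomorphism. The rotationally invariant mode is an ODE, and its solution with zero data at $s=0$ is $O(1+s^2)$.

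Since $|s|\le|\log\tb|$ on this region, we can solve the catenoid equation with right side $f_1+\langle c_i,Z_i\rangle$, with $Z_i(v)=0$, and with $v,c_i=O_*(1)$. By adding a multiple of the dilation field $1-s\tanh s$ we arrange that $\int\langle dv,d\chi_i\rangle=0$. We multiply by $1-\chi_0(\db_i/\tb^{1/3})$, sum over $i$, and call the result $v_1$. Then $\Pi(\chi v_1)=O_*(\tb^{2/3})$. Hence, up to an admissible error,
$$
\Scal'v_1=f+\sum\langle c_i,Z_i\rangle-f_2,
$$
where $f_2$ is supported in $\{\db\ge4\rho\}$ and $\|\db^2f_2\|_0=O_*(1)$.

\emph{Step 2: The sphere.} Let $w:=(\Pi-\Lcal)^{-1}f_2$. By \eqref{EG} and Schauder estimates, $w=O_*(1)$. Since $\Delta w=O_*(1)$ on $D_{p_i}(4\rho)$, we have $\int\langle dw,d\chi_i\rangle=O_*(\rho^2)$. For the same reason $w-w(p_i)=O_*(1)\db_i/\rho$ on $D_{p_i}(3\rho)$, in the rescaled norms. Let $v_2:=w$ away from these discs, and on them let
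$$
v_2:=\chi_i\,w(p_i)+\chi_0(\db_i/3\tau_i)\,(w-w(p_i)).
$$
The variation of $J_i$ is $w(p_i)+O_*(\rho^2)$, so the two multiples of $\Delta\chi_i$ in \eqref{ES} cancel. The second cutoff creates an error $O_*(\tb/\rho)$. So does the difference between the Jacobi operators of $\Sigma_{\xi,0}$ and $\Sph^2$, whose relative size is $O_*(\tb)/\db$. Thus $\Scal'v_2=f_2$ up to an admissible error, and $v_1+v_2$ is the required approximate solution.
\end{proof}

\subsection*{The reduction to finite dimensions}
\begin{prop}\label{Pglue}
There is a smooth function $\Ecal$ on $\mathcal U$, invariant under $O(3)$ and relabeling, with $\|\Ecal\|_{C^2}\le\tb^{9/4}$ and the following property. Suppose that $\xi$ is a critical point of $\Hcal+\Ecal$, and that $\varphi\ge\delta\tb$ on the circles $x_3=\pm\frac12$. Then there is a minimal doubling $M$ with $N$ holes, such that $M$ is a small perturbation of a catenoid of size $\tau_i$ near $p_i$ and
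$$
8\pi-|M|=(\pi+o(1))\sum_i\tau_i^2\qquad\text{as }\tb\to0 .
$$
Moreover $M$ has all the symmetries of $\xi$.
\end{prop}

\begin{proof}
\emph{Step 1: The function $\Ecal$.} By \ref{Linit}, \ref{Llinear}, and the contraction principle, there is a unique small $v=v(\xi)$ with $\Scal(\xi,v)=\sum\langle c_i,Z_i\rangle$ and $Z_i(v)=0$. It is smooth in $\xi$, and $\|v\|_2=O_*(\tb^{4/3})$. Differentiating the equation gives the same bound for two derivatives in $\xi$. Let $\Sigma_\xi:=\Sigma_{\xi,v(\xi)}$ and define $\Ecal$ by
$$
\Fcal(\xi,\Sigma_\xi)=4\pi+\pi(\Hcal+\Ecal).
$$
The correction $v$ changes $\Fcal$ by $O_*(\tb^{8/3})$, so the bound on $\Ecal$ follows from \ref{Linit}.ii. The construction commutes with $O(3)$ and with relabeling.

\emph{Step 2: Minimality.} Let $\xi$ be critical and let $\dot\xi$ be a variation. On the $i$-th core the velocity of $\Sigma_\xi$ is the sum of the Killing field which moves $p_i$, a term $O(|\dot\tau_i|)$, and $\dot v\mathbf n$, where $Z_i(\dot v)=0$. The tangent planes of $\Sigma_\xi$ there are within $O_*(\tb^{1/3})$ of those of the catenoid. The explicit dependence of $\Fcal$ on $\xi$ is through $\tau_i$, $\ell$, and the cutoffs $\chi_i$. Hence
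$$
0=2\pi\sum J_i\dot\tau_i-\langle b,\dot\ell\rangle+\sum\langle c_i,\dot p_i\rangle
+O_*(1)\,|c|\,|\dot\tau|+O_*(\tb^{1/3})\,(|J|+\|b\|+|c|)\,|\dot p| .
$$
Varying $\ell$ gives $b=0$. Varying $\tau$ gives $|J|=O_*(1)|c|$. Varying $p$ then gives $|c|=O_*(\tb^{1/3})|c|$. Thus $b$, $J$, and $c$ all vanish, and $\Sigma_\xi$ together with its mirror image is a smooth minimal surface $M$.

\emph{Step 3: Embeddedness and area.} Since $\xi$ is critical, $J_i^0$ and $\sum\tau_ip_i$ are $O_*(\tb^{4/3})$. Hence $\varphi\ge\tau_i$ on $\partial D_{p_i}(\rho)$, and both $\Lcal\varphi$ and $u-\varphi$ are $O_*(\tb^{4/3})$ where $\db\ge\rho$. The circles $x_3=\pm\frac12$ cut $\Sph^2$ into three parts, on each of which $|x_3|$ or $\phie$ is a Jacobi field not less than $\frac12$. The maximum principle gives $u\ge c\delta\tb$ where $\db\ge\rho$. Elsewhere $M$ is a small symmetric $C^2$ perturbation of catenoids, so $M$ is a minimal doubling. Finally the identity
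$$
\sum\tau_i\partial_{\tau_i}\Hcal+\partial_\ell\Hcal(\ell)=2\Hcal+\sum\tau_i^2
$$
gives $\Hcal=-\frac12\sum\tau_i^2+O_*(\tb^{7/3})$, and the area formula follows.
\end{proof}

The area formula agrees with \cite[Theorem A]{KM}.

\section{LD solutions in the case of a circle and two polar clusters}

\subsection*{Basic definitions}
Fix $k_\pm\ge0$ with $k:=k_++k_-\ge1$. Let $m$ be large and, in this section, let $L:=\log m$. For $a\in\mathbb Z_m$ set $\theta_a:=2\pi a/m$. We use $m$ points $p_a$ of latitude $y_a$ and longitude $\theta_a+\omega_a$, and $k$ points $p_j=\exp_{P_\pm}(m^{-1/4}\zeta_j)$, of which $k_\pm$ are near $P_\pm$. Their weights are
$$
t_a:=\frac2m(1+s_a)\quad\text{with }\sum_as_a=0,\qquad\qquad t_j:=\frac{\sigma_j}{\sqrt m}.
$$
We take $\xi=(p,\,2e^{-\lambda\sqrt m}t,\,2e^{-\lambda\sqrt m}\ell)$ with $\ell=\sum\ell_nx_n$. Then $\Hcal=4e^{-2\lambda\sqrt m}\Jcal$, where, with sums over all $m+k$ points,
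$$
\Jcal:=\sum_{i,i'}t_it_{i'}G(p_i,p_{i'})+2\sum_it_i\ell(p_i)+\sum_it_i^2\big(\log t_i-\tfrac12-\lambda\sqrt m\big).
$$
The parameters $\lambda$ and $\sigma_j$ vary near $\lambda_0:=\sqrt k/2$ and $\sigma_0:=2/\sqrt k$. We define
$$
\W(\sigma,\zeta):=\sum_{j\ne j'}\sigma_j\sigma_{j'}\log|\zeta_j-\zeta_{j'}|-\sum_j\sigma_j|\zeta_j|^2,
$$
where the first sum is over ordered pairs at the same pole. Let $\W_0(\zeta)$ be its value when all $\sigma_j=\sigma_0$. This function tends to $-\infty$ at collisions and at infinity. We let $\zeta$ range over the compact set $\mathcal Z:=\{\W_0\ge\max\W_0-1\}$.

Hats denote Fourier coefficients on $\mathbb Z_m$, indexed by $|l|\le m/2$. We impose $\widehat\omega_0=\widehat y_{\pm1}=0$. This defines a slice transverse to the orbits of $SO(3)$, so critical points of $\Hcal+\Ecal$ on the slice are critical points. We group the variables by their parity under reflection through $\Cir$, writing $X=(X_o,X_e)$ with $X_o=(y,\ell_3)$ and $X_e=(\omega,s,\ell_1,\ell_2)$. As in the study of vortex sheets \cite{DR} we use norms of Wiener type:
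$$
\|X\|:=\sum_l(1+|l|)(|\widehat y_l|+|\widehat\omega_l|)+\sum_l|\widehat s_l|+|\ell| .
$$
Gradients are taken on the slice with respect to the inner product $\frac1m\sum_a$, and they are measured by $\|f\|_{\mathrm w}:=\sum_l|\widehat f_l|$.

\subsection*{The bridges on the circle}
Write $\Jcal=\Jcal_1+\Jcal_2+\Jcal_3$. Here $\Jcal_1$ collects the terms which involve no polar point, $\Jcal_3$ is independent of $X$, and
$$
\Jcal_2:=2\sum_jt_j\Big(\sum_at_aG(p_j,p_a)+\ell(p_j)\Big).
$$
The function $\Jcal_1$ is even in $X_o$, and $\nabla\Jcal_1(0)=0$ by symmetry. Its Hessian at $0$ therefore consists of two blocks $\mathbf A_o$ and $\mathbf A_e$.

\begin{lemma}\label{Lcircle}
(i). $\nabla\Jcal_1$ extends holomorphically to a ball of fixed radius, where it is $O(L)$.
\newline (ii). $\|\mathbf A_o^{-1}f\|\le C\|f\|_{\mathrm w}$.
\newline (iii). $\|\mathbf A_e^{-1}f\|\le C\|f\|_{\mathrm w}+CL\sqrt m\sum_{l\ne0}|\widehat f_{s,l}-\widehat f_{\omega,l}/(\mathrm il)|$, where $f_s$ and $f_\omega$ are the components of $f$ dual to $s$ and $\omega$.
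\end{lemma}

\begin{proof}
Let $0<|b|\le m/2$. The quotients $(y_{a+b}-y_a)/\theta_b$ and $(\omega_{a+b}-\omega_a)/\theta_b$, as functions of $a$, have $\|\cdot\|_{\mathrm w}\le\|X\|$. The ratio $|p_{a+b}-p_a|^2/(4\sin^2(\theta_b/2))$ is close to $1$ and is an analytic function of these quotients and of $y_a,y_{a+b}$, uniformly in $b$. Since $\|\cdot\|_{\mathrm w}$ is an algebra norm, the pairs $(a,a+b)$ contribute $O(1/|b|)$ to the gradient. Summing over $b$ gives (i).

For (ii) and (iii) we use, for $1\le l\le m/2$, the identities
$$
\sum_{b\ne0}\frac{1-\cos l\theta_b}{4\sin^2(\theta_b/2)}=\frac{l(m-l)}2,\qquad\sum_{b\ne0}\sin l\theta_b\,\cot\frac{\theta_b}2=m-2l .
$$
We also use that if $|F'(\theta)|\le C/|\theta|$, then $\frac1m\sum_{b\ne0}F(\theta_b)e^{-\mathrm il\theta_b}$ is within $CL/m$ of the $l$-th Fourier coefficient of $F$. This holds because $F$, truncated at $|\theta|=1/m$, has variation $O(L)$.

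The derivative of $G(x,p)$ with respect to $x\cdot p=\cos\theta$ is
$$
\log|2\sin(\theta/2)|-\frac1{4\sin^2(\theta/2)}+\text{const}.
$$
The coefficient of $|\widehat y_l|^2$ in $\Jcal_1/4$ is the discrete average of this function times $\cos l\theta-\cos\theta$. For $l\ge2$ it equals
$$
\frac{(l-1)(m-l-1)}{2m}+\frac12-\frac1{2l}+O(L/m)\ \ge\ cl .
$$
The remaining odd quadratic terms are $O(1)\widehat y_0^{\,2}+\widehat y_0\ell_3$. This proves (ii).

Along $\Cir$ the function $G$ has Fourier coefficients $g_0=0$ and $g_l=-l/(2l^2-2)$ for $l\ge2$. It differs from $\log|2\sin(\theta/2)|$ by a $C^1$ function whose third derivative is $O(1/|\theta|)$. The terms of $\Jcal_1/4$ which are quadratic in $(\widehat s_l,\widehat\omega_l)$ are therefore
$$
\Big(g_l-\frac\lambda{\sqrt m}+O\big(\tfrac Lm\big)\Big)|\widehat s_l|^2
-2\Big(g_l+O\big(\tfrac Lm\big)\Big)\mathrm{Re}\big(\overline{\widehat s_l}\,\mathrm il\widehat\omega_l\big)
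+\Big(g_l+\frac1{2m}+O\big(\tfrac L{ml^2}\big)\Big)|l\widehat\omega_l|^2 .
$$
In terms of the density variation $\mu_l:=\widehat s_l-\mathrm il\widehat\omega_l$ this becomes
$$
\Big(g_l+\frac1{2m}+O\big(\tfrac L{ml^2}\big)\Big)|\mu_l|^2-\Big(\frac\lambda{\sqrt m}+O\big(\tfrac Lm\big)\Big)|\widehat s_l|^2+O\big(\tfrac Lm\big)|\mu_l||\widehat s_l| .
$$
For $l\ge2$ the first coefficient is at most $-1/(5l)$. For $l=1$ the variables $\ell_1,\ell_2$ pair nondegenerately with $\mu_1$ and with nothing else. In the variables $(\mu_l,\widehat s_l)$ the components of $f$ are $\widehat f_{\omega,l}/(\mathrm il)$ and $\widehat f_{s,l}-\widehat f_{\omega,l}/(\mathrm il)$. Inverting these matrices gives (iii).
\end{proof}

The large factor in (iii) comes from sliding the points along the circle while adjusting their weights so as to preserve the density. An external potential does not excite this motion, and the next proof depends on that fact.

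\begin{lemma}\label{Lreduce}
There is a critical point $X(\lambda,\sigma,\zeta)=O(m^{-1/2})$ of $\Jcal$ in the variables $X$, with inverse Hessian $O(m)$. It is smooth in $\zeta$ and holomorphic in $(\lambda,\sigma)$ on a fixed complex neighborhood. The critical value is
$$
\Jcal^*=m^{-1/2}\Jcal_0+m^{-1}(\mathcal C_m+\W)+O(L^Cm^{-3/2}),\qquad \Jcal_0:=2\sum\sigma_j-\lambda\Big(4+\sum\sigma_j^2\Big),
$$
where $\mathcal C_m=O(L)$ is holomorphic and independent of $\zeta$.
\end{lemma}

\begin{proof}
Let $\Jcal_2^0$ be the value of $\Jcal_2$ at $\zeta=0$. On a complex ball of fixed radius, $\nabla\Jcal_2^0=O(m^{-1/2})$ and $\nabla(\Jcal_2-\Jcal_2^0)=O(m^{-3/4})$. By the implicit function theorem in the two variables $(\widehat y_0,\ell_3)$, and by symmetry, $\Jcal_1+\Jcal_2^0$ has a critical point $X^0=O(m^{-1/2})$ at which all other variables vanish.

Let $\mathbf A$ be its Hessian at $X^0$. By \ref{Lcircle}.i and Cauchy's estimates, $\mathbf A$ differs from $\mathbf A_o\oplus\mathbf A_e$ by $O(Lm^{-1/2})$. In the even-even block the difference is only $O(L/m)$, because $\Jcal_1$ is even in $X_o$ and $\Jcal_2^0$ does not depend on $X_e$ when $y$ is constant. Hence $\mathbf AX=f$ implies
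$$
\|X_o\|\le C\|f\|_{\mathrm w}+CLm^{-1/2}\|X_e\|,\qquad
\|X_e\|\le\|\mathbf A_e^{-1}f_e\|+CL^2\|X_o\|+CL^2m^{-1/2}\|X_e\| .
$$
Thus $\|\mathbf A^{-1}f\|\le C\|\mathbf A_e^{-1}f_e\|+CL^2\|f\|_{\mathrm w}$, and in particular $\|\mathbf A^{-1}\|\le CL\sqrt m$.

Now let $f:=\nabla\Jcal(X^0)=O(m^{-3/4})$. Up to constants, $f_s=U(\theta_a)$ and $f_\omega=U'(\theta_a)$, where $U$ is a function of the longitude all of whose derivatives are $O(m^{-3/4})$. The sum in \ref{Lcircle}.iii involves only Fourier coefficients of $U$ of order at least $m/2$, so it is $O(m^{-2})$. Therefore $\|\mathbf A^{-1}f\|\le CL^2m^{-3/4}$. On a ball about $X^0$ of twice this radius, the map $X\mapsto X-\mathbf A^{-1}\nabla\Jcal(X)$ has Lipschitz constant $O(L^4m^{-1/4})$. Its fixed point is the required critical point, and $\Jcal^*=\Jcal(X^0)+O(L^Cm^{-3/2})$.

It remains to expand $\Jcal(X^0)$. Since $g_0=0$, we have $\Jcal_1(X^0)=-4\lambda m^{-1/2}+O(L/m)$. Near the poles $\sum_at_aG(\cdot,p_a)+\ell$ is rotationally invariant up to an exponentially small error, and it equals $|x_3|+O(m^{-1/2})$ in $C^2$. Hence $\Jcal_2(X^0)$ contributes $2\sum\sigma_j$ to $\Jcal_0$ and $-\sum\sigma_j|\zeta_j|^2$ to $\W$. By \eqref{EG}, $\Jcal_3$ contributes the remaining terms.
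\end{proof}

\subsection*{The polar clusters}
\begin{prop}\label{Pcrit}
Let $\tb:=e^{-\lambda_0\sqrt m}$. For large $m$ the function $\Hcal+\Ecal$ has a critical point in the above family with $\zeta\in\mathcal Z$, $X=O(m^{-1/2})$, $\sigma_j\to\sigma_0$, and $\lambda=\lambda_0+O(Lm^{-1/2})$. It satisfies $\varphi\ge\delta\tb$ on the circles $x_3=\pm\frac12$.
\end{prop}

\begin{proof}
The critical point equations of $e^{-2\lambda\sqrt m}\Jcal^*$ in $(\sigma,\lambda)$ are
$$
\partial_\sigma\Jcal^*=0,\qquad \Jcal^*=\frac{\partial_\lambda\Jcal^*}{2\sqrt m}.
$$
After multiplication by $\sqrt m$ they form a holomorphic perturbation, of size $O(Lm^{-1/2})$, of the system $\partial_\sigma\Jcal_0=0$, $\Jcal_0=0$. This system has the nondegenerate solution $(\sigma_0,\lambda_0)$, at which $\partial_\lambda\Jcal_0=-8$. We obtain a unique nearby solution $(\sigma(\zeta),\lambda(\zeta))$. By \ref{Lreduce},
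$$
\sqrt m\,\lambda(\zeta)=\Lambda_m+\tfrac18\W_0(\zeta)+o(1),\qquad\Jcal^*=-\frac{4+o(1)}m,
$$
where $\Lambda_m=\lambda_0\sqrt m+O(L)$ does not depend on $\zeta$. At this solution we therefore have, uniformly on $\mathcal Z$,
\begin{equation}\label{Ered}
-\tfrac12\log(-\Hcal)=\text{const}+\tfrac18\W_0(\zeta)+o(1).
\end{equation}

These parameters lie in $\mathcal U$. Near them the derivatives of $\tb^{-2}\Hcal$ up to order three, and the inverse of its Hessian in $(X,\sigma,\lambda)$, are bounded by powers of $m$. On the other hand $\tb^{-2}\Ecal=O(e^{-c\sqrt m})$ in $C^2$. The implicit function theorem thus eliminates $(X,\sigma,\lambda)$ from $\Hcal+\Ecal$ as well, and \eqref{Ered} persists. The resulting function of $\zeta$ has its maximum in the interior of $\mathcal Z$, which gives the critical point. The last claim holds because $\frac12e^{\lambda\sqrt m}\varphi\to|x_3|$ away from $\Cir$ and the poles.
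\end{proof}

\section{From minimal doublings to LD solutions}

We return to the notation of section 2.

\begin{convention}\label{Cseq}
In this section and the next we consider a sequence of minimal doublings with
$$
N\to\infty,\qquad\Lambda=o(N),\qquad L^{25}\le C\Lambda,\quad\text{where }L:=\log N .
$$
We write $\negl$ for quantities which decay faster than every power of $N$, such as $A^c$. We call a circle of radius $R$ \emph{clear} if $\db\ge R/(10N)$ on it. For small $R$, every point is the center of a clear circle with radius in $[R,2R]$.
\end{convention}

\subsection*{Repulsion of the holes}
By \ref{Lcons}.i and \ref{Larea} we can write $\Lcal u=2\pi\sum\tau_i\delta_{p_i}+\dv F+f$, where $F$ and $f$ have mass at most $CA^2$. Where $\db\ge CA$ they are of size $A^3\db^{-3}$, with corresponding bounds on their derivatives. Convolving with $G$, and setting $\phi:=\sum t_iG(\cdot,p_i)+\Pi u/A$, we obtain
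\begin{equation}\label{Eapprox}
|u/A-\phi|+\db\,|\nabla(u/A-\phi)|\le CA/\db\qquad\text{where }\db\ge CA .
\end{equation}
Similarly $\|u/A-\phi\|_{L^1}\le CA$. Testing with linear functions gives $\sum t_ip_i=O(A)$, and so $\Lcal\phi=2\pi\sum t_i\delta_{p_i}+O(A)$.

The next lemma is a counterpart, for actual surfaces, of the separation estimate for critical points in \cite{CS}.

\begin{lemma}\label{Lrepel}
For $i\ne j$ and $d:=\db_i(p_j)$ we have $t_it_j\le Cd+CN^3A/d$.
\end{lemma}

\begin{proof}
We may assume $d\ge N^2A$. The unit vectors $e$ with $e\cdot p_i\ge cd$ and $e\cdot p_j\le-cd$ form a set of area at least $cd$. For one of them the hemisphere $B:=\{x\cdot e>0\}$ satisfies $\db\ge cd/N$ on $\partial B$. There $T-g=-S(u)+O(A^2+|du|^4)$. Since $\|f_M\|_{L^1}\le CA^2$, \ref{Lcons}.iii and \eqref{Eapprox} give
$$
\Big|\int_{\partial B}S(\phi)(n,n)\Big|\le C+CA\int_{\partial B}\db^{-3}\le C+CN^3A/d^2 .
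$$
We apply the divergence theorem to $S(\phi)$ and the conformal field $\Xi=\nabla(x\cdot e)$. We have
$$
\Xi\cdot\nabla_xG(x,y)=\frac{e\cdot(x-y)}{|x-y|^2}+O(1),
$$
so the singular terms of pairs of points in $B$ cancel. Up to a bounded error the left side above is thus
$$
2\pi\sum_{p_a\in B,\ p_b\notin B}t_at_b\,\frac{e\cdot(p_a-p_b)}{|p_a-p_b|^2}.
$$
All terms are positive, and the term $(i,j)$ is at least $ct_it_j/d$.
\end{proof}

We call the $i$-th hole \emph{large} if $t_i\ge N^{-3}$.

\begin{lemma}\label{Lone}
If the $i$-th hole is large, then $|K_i|=(\pi+o(1))\tau_i^2$, and $t_j\le CN^{-7}$ for every other $p_j\in D_{p_i}(N^{-10})$.
\end{lemma}

\begin{proof}
For $\db_i(p_j)\ge A^{1/2}$ the bound on $t_j$ follows from \ref{Lrepel}. Next let $B$ be any disc of radius at most $N^CA^{1/2}$, with $\db\ge N^{-C}A^{1/2}$ on $\partial B$. There $|T-g|\le N^CA$, so the inequality in \ref{Lcons}.iii gives
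\begin{equation}\label{Eq}
\int_Bq=|K\cap B|+A^2\negl .
\end{equation}
Now take $B$ bounded by a clear circle about $p_i$ of radius $R\in[A^{1/2},2A^{1/2}]$, and let $t_B:=\sum_{p_j\in B}t_j$. By \ref{Lrepel}, the holes at distances between $A^{3/4}$ and $A^{1/4}$ from $p_i$ have $t_j=\negl$. Hence $du/A=t_B\,d\log\db_i+R^{-1}\negl$ on $\partial B$. The identity in \ref{Lcons}.iii then reads
$$
\pi A^2t_B^2=2|K\cap B|-\int_Bq+A^2\negl=|K\cap B|+A^2\negl .
$$
The isoperimetric inequality gives $|K_j|\le\pi\tau_j^2(1+CA^2)$. It follows that $t_B^2-\sum_{p_j\in B}t_j^2=\negl$. Thus $t_j=\negl$ for the other holes in $B$, and $|K_i|=(\pi+o(1))\tau_i^2$.
\end{proof}

\subsection*{The matching conditions}
\begin{lemma}\label{Lflux}
Let $\Gamma$ be a component of $\Sigma\cap\{h<h_0\}$ which projects into a disc of small radius $R\ge A$. Suppose that $\Gamma$ contains a waist and that its waists have total length at most $2\pi\tau$. Then $h_0\le C\tau\log(2+R/\tau)$.
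\end{lemma}

\begin{proof}
Let $a(s)$ be the area of $\Gamma\cap\{h<s\}$ and $l(s)$ the length of $\Gamma\cap\{h=s\}$. Since $h$ is superharmonic, its flux through this level set is at most $2\pi\tau$. The coarea formula gives $l^2\le2\pi\tau a'$. The monotonicity formula at a point of a waist gives $a\ge cs^2$, and the Michael--Simon inequality \cite{MS} gives $a\le C(l+\tau)^2$. Hence $a'\ge ca/\tau$ and $a\ge\tau^2$ for $s\ge C\tau$. Since $a\le CR^2$ by \ref{Larea}, the claim follows.
\end{proof}

Let $r:=N^{-20}$. Let $\Phi\ge0$ be the convolution of $u/A$ with a smooth nonnegative radial bump of radius $r$, normalized so that it preserves linear functions. By the mean value property for $\Lcal$, we have $\Phi=u/A+\negl$ in $C^1$ where $\db\ge2r$. Up to $\negl$, $\Lcal\Phi$ is a sum of bumps of mass $(2\pi+o(1))t_i$ supported in the discs $D_{p_i}(r)$. We set
$$
\bar t_i:=t_i+N^{-2},\qquad E:=\sum_i\frac{\bar t_i^{\,2}}{(\db_i+r)^2}.
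$$

\begin{prop}\label{PLD}
The following hold, uniformly in $i$.
\newline (i). $\Phi=(1+o(1))\Lambda t_i+O(\Lambda N^{-2})$ on $D_{p_i}(r)$.
\newline (ii). $|S(\Phi)-\Bcal(\Phi^2)|\le CE$ on $\Sph^2$, and $\|\Pi(\Phi^2)\|\le C\sum\bar t_i^{\,2}$.
\end{prop}

\begin{proof}
\emph{Step 1: Large holes.} Let $R_0:=N^{-16}$ and suppose that the $i$-th hole is large. By \ref{Lone} the other holes within $N^{-10}$ have total weight at most $CN^{-6}$. Since $\Lambda\le N$, \eqref{Eapprox} gives a constant $b_i$ such that
$$
u/A=t_i\log\db_i+b_i+O(N^{-5})\qquad\text{on }D_{p_i}(2R_0)\cap\{\db\ge N^{10}A\}.
$$
Take a clear circle about $p_i$ with radius in $[N^{12}A,2N^{12}A]$. The minimum of $u$ on it is nonnegative, and it is at most $C\tau_iL$ by \ref{Lflux}. Hence $b_i=t_i(\Lambda+O(L))$, and (i) follows for this hole.

\emph{Step 2: A large hole is the only hole within $R_0$.} Rescale $M$ about $p_i$ by $1/\tau_i$. A subsequence converges to a stationary integral varifold $V$ in $\R^3$ which is symmetric under $z\mapsto-z$. Its area ratios are at most $2$, by \ref{Larea} and monotonicity. By \ref{Lone} and Bonnesen's inequality the hole converges to a round disc. The support of $V$ contains the boundary of this disc and misses its interior.

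If $V$ had a point of density $2$, it would be a cone about that point and about its mirror image, and hence about a point of $\{z=0\}$. Its support would then cover the disc. So all densities are less than $2$. Moreover $V$ is a cycle modulo $2$ \cite{Wh}. The link of any tangent cone is a geodesic net \cite{AA}, which therefore has no vertices and has multiplicity one. By Allard's theorem \cite{Al}, $V$ is smooth and the convergence is smooth.

Let $h_0:=AN^{-4}$, which is $o(\tau_i)$. By the smooth convergence, the component of $\Sigma\cap\{h<h_0\}$ which contains the $i$-th waist contains no other waist. Suppose that some other $p_j$ lies in $D_{p_i}(R_0)$, and let $\Gamma$ be the component containing its waist. By Step 1, $\Gamma$ cannot cross a clear circle about $p_i$ with radius in $[R_0,2R_0]$. Then \ref{Lflux} with $\tau=CAN^{-6}$ gives $h_0\le CAN^{-5}$, a contradiction.

\emph{Step 3: The other holes.} If the $i$-th hole is not large, then by Step 2 the holes within $R_0$ have total weight at most $N^{-2}$. By \ref{Lflux}, $u/A\le C\Lambda N^{-2}$ at some point of a clear circle about $p_i$ with radius in $[r,2r]$. By \eqref{Eapprox}, the values of $\Phi$ on $D_{p_i}(r)$ differ from this one by at most $CLN^{-2}+Cr/R_0$. This completes the proof of (i).

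\emph{Step 4: The stress tensor.} By \ref{Lcons}.ii, $S(\Phi)=\Bcal(A^{-2}f_M)+\negl$ where $\db\ge3r$. The function $\mathsf e:=A^{-2}f_M-\Phi^2$ is $\negl$ in $C^1$ where $\db\ge2r$. We bound its three parts on $\{\db\le2r\}$.

The part $A^{-2}h^2-\Phi^2$ is bounded, so its mass on $D_{p_i}(2r)$ is at most $Cr^2$. The part $A^{-2}1_K$ has mass at most $Ct_i^2$ on $K_i$. For $q$ we cover the discs $D_{p_i}(A^{1/2})$, by merging discs which meet, with disjoint discs of radius at most $NA^{1/2}$. On each of them \eqref{Eq} applies, and outside them $\int q\le CNA^3$. Hence $\|\mathsf e\|_{L^1}\le C\sum\bar t_i^{\,2}$, and $|\Bcal\mathsf e|\le CE$ where $\db\ge3r$. Since $\Pi f_M=0$, it remains only to consider points with $\db_i\le3r$.

There $|d\Phi|\le C\bar t_i/r$ by Steps 2 and 3. Since $\Phi\le C$ and $|d\Phi|\le C/r$, we also have
\begin{equation}\label{Esup}
|\Bcal(\Phi^2)|\le CL\quad\text{on }\Sph^2 .
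\end{equation}
Thus both tensors in (ii) are bounded by $CE$ at these points.
\end{proof}

\section{Counting the holes}

We set $v:=\Phi^2$ and $\epsilon:=\Lambda\sum t_i^2$. By the Cauchy--Schwarz inequality and \ref{PLD}.i,
\begin{equation}\label{Eeps}
\frac{4\Lambda}N\le\epsilon\le C,\qquad\int|\Phi\Lcal\Phi|\le C\epsilon,\qquad\int\Phi\Lcal\Phi=(2\pi+o(1))\epsilon,\qquad\int E\le\frac{CL\epsilon}\Lambda .
\end{equation}
Moreover $v$ satisfies
\begin{equation}\label{Ev}
\Delta v+4v=2|d\Phi|^2+2\Phi\Lcal\Phi=2|\Bcal v|+2\Phi\Lcal\Phi+O(E).
\end{equation}
On a disc $B$ of radius $R$ the oscillation of $\Phi$ is at most $C\sup_x\int_B|d\Phi|/\db_x$, and we have $|d\Phi|\le|\Bcal v|^{1/2}+CE^{1/2}$. Using \eqref{Esup} and the bound on $\Bcal v$ in $L^2$, and treating $\db_x\le r^2$ separately, we obtain
\begin{equation}\label{Eosc}
\osc_B\Phi\le C\min(R^{1/2},L^{1/2}R)+C\Big(L\int_BE\Big)^{1/2}+Cr .
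\end{equation}
Let $\ell$ be a linear function which minimizes $\|v-\ell^2\|_{L^2}$. We rotate each surface so that $\ell$ is a nonnegative multiple of $x_3$. In the proofs below we pass to subsequences freely.

\subsection*{The limit of the heights}
\begin{lemma}\label{Llimit}
$\Phi\to|x_3|$ uniformly, $\ell\to x_3$, and $\epsilon\to0$.
\end{lemma}

\begin{proof}
By \eqref{Eosc}, $\Phi$ converges uniformly to some $\psi\ge0$ in $C^{1/2}$, and $\Lcal\psi$ is a positive measure of mass $4\pi$. The convergence holds also in $W^{1,1}$. Hence \ref{PLD}.ii gives $S(\psi)=\Bcal(\psi^2)$ and $\dv S(\psi)=-d(\psi^2)$. In particular $|d\psi|$ is continuous. Some $t_i$ is at most $2/N$, so $\psi$ has a zero by \ref{PLD}.i.

We now use a spherical form of Weiss's monotonicity formula \cite{We}. Choose coordinates in which $g=\sech^2y\,(dy^2+d\theta^2)$ and the zero is at $y=-\infty$. With averages taken in $\theta$, set $I:=\avg\psi^2$ and $P:=\avg(\psi_\theta^2-\psi_y^2)$. The divergence identity gives $P'=2\sech^2y\;I'$, and we have
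$$
I''=4\avg\psi_y^2+2P-4\sech^2y\;I+2\sech^2y\,\avg(\psi\Lcal\psi).
$$
It follows that $Q:=(e^{-2y}I)'+(1+e^{-2y})P$ satisfies
$$
Q'=e^{-2y}\big(4\avg(\psi_y+\psi\tanh y)^2+2\sech^2y\,\avg(\psi\Lcal\psi)\big)\ge0 .
$$
Since $\psi$ is Lipschitz, $Q\to0$ as $y\to+\infty$. As $y\to-\infty$, the function $e^{-2y}I$ is bounded and $P=O(e^{4y})$, so the monotone function $Q$ tends to $0$ there too. Hence $Q'\equiv0$.

Therefore $\psi=F(\theta)\sech y$ with $F(F''+F)=0$, and $|F'|$ is continuous. This forces $F=a|\sin(\theta-\theta_0)|$. So $\psi$ is the absolute value of a linear function, and the mass of $\Lcal\psi$ gives $a=1$. Our choice of rotation gives $\psi=|x_3|$, and $\epsilon\to0$ by \eqref{Eeps}.
\end{proof}

\subsection*{The polar holes}
Let $k$ be the number of points $p_i$ with $|x_3|>\frac12$.

\begin{lemma}\label{Lpolar}
Let $\eta:=\epsilon+\|v-\ell^2\|_{L^2}$. The functions $(v-\ell^2)/\eta$ are bounded in $W^{1,3/2}$. Along a subsequence there are $a_\pm\ge0$ and a linear function $\ell'$ such that the following hold.
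\newline (i). $(\Phi-|\ell|)/\eta\to a_\pm\phie\pm\ell'$ in $W^{1,3/2}_{loc}(\{\pm x_3>0\})$.
\newline (ii). $\epsilon/\eta\to2(a_++a_-)>0$.
\newline (iii). $k=(\frac12+o(1))\Lambda\epsilon$, and in particular $k\ge1$. A compact set disjoint from $\Cir$ and the poles contains $o(k)$ of the points $p_i$. Moreover $\Lambda\sum_{|x_3|\le1/2}t_i^2=(\frac12+o(1))\epsilon$.
\end{lemma}

\begin{proof}
We have $\Delta\ell^2+4\ell^2=2|\Bcal(\ell^2)|$. Subtracting this from \eqref{Ev} gives $\|\Delta(v-\ell^2)\|_{L^1}\le C\eta$. Hence $(v-\ell^2)/\eta$ converges in $W^{1,3/2}$, and so in $L^2$, to some $w$. By the choice of $\ell$, $w$ is orthogonal to $x_3\ell'$ for all linear $\ell'$. By \ref{PLD}.ii, $\Pi w=0$.

Away from $\Cir$ the masses of $\Lcal\Phi/\eta$ are locally bounded, by \eqref{Eeps}. Thus $(\Phi-|\ell|)/\eta$ converges there in $W^{1,3/2}_{loc}$ to $\psi:=w/(2|x_3|)$. Since $\int E=o(\eta)$, we can linearize \ref{PLD}.ii. With $\alpha:=\sgn(x_3)\,d\psi$ we obtain, almost everywhere,
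\begin{equation}\label{Elin}
dx_3\otimes\alpha+\alpha\otimes dx_3-\langle dx_3,\alpha\rangle g=\Bcal w .
\end{equation}
Taking the divergence away from $\Cir$ gives $(\Lcal\psi)\,dx_3=0$. Hence $\Lcal\psi=2\pi(a_+\delta_{P_+}+a_-\delta_{P_-})$ there, with $a_\pm\ge0$.

The right side of \eqref{Elin} lies in $W^{1,3/2}(\Sph^2)$, and $dx_3\ne0$ near $\Cir$. So $\alpha$ is in $W^{1,3/2}$ \emph{across} $\Cir$. It is exact on either side, and hence $\alpha=df$ near $\Cir$ with $f\in W^{2,3/2}$. After adding a constant to $f$ we have $\psi=\sgn(x_3)f+a_0$ for some constant $a_0$. The function $F:=\sgn(x_3)(\psi-a_0\phie)$ is then in $W^{2,3/2}$ near $\Cir$, and on all of $\Sph^2$ it satisfies
$$
\Lcal F=2\pi(a_+-a_0)\delta_{P_+}-2\pi(a_--a_0)\delta_{P_-}.
$$
Testing with $x_3$ gives $a_++a_-=2a_0$. Thus $F=(a_+-a_0)\phie+\ell'$, which proves (i).

Next we integrate the equation for $v-\ell^2$ and divide by $\eta$. By \eqref{Eeps} and \eqref{Elin},
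$$
4\pi\lim\frac\epsilon\eta=4\int_{\Sph^2\setminus\Cir}\big(2|x_3|\psi-\langle d|x_3|,d\psi\rangle\big)=8\pi(a_++a_-).
$$
If this vanished, then $w=2x_3\ell'$, and so $w=0$ by orthogonality. This contradicts $\lim\epsilon/\eta+\|w\|_{L^2}=1$, and (ii) follows.

By (i) and (ii), the measures $\epsilon^{-1}\sum t_i\delta_{p_i}$ converge away from $\Cir$ to a measure of mass $\frac12$ supported at the poles. By \ref{PLD}.i and \ref{Llimit}, $\Lambda t_i=|x_3(p_i)|+o(1)$. These two facts give (iii).
\end{proof}

\subsection*{The holes near the circle}
\begin{lemma}\label{Lmin}
$\min\Phi\ge(\frac14-o(1))\epsilon$.
\end{lemma}

\begin{proof}
Let $x$ be a minimum point. We may assume $\Phi(x)\le\epsilon$, so that $x$ tends to $\Cir$. By \ref{Lpolar}.iii we have $\epsilon\ge1/\Lambda$. Let $R_1:=\epsilon/L$.

\emph{Step 1: The holes near $x$.} Let $R\ge R_1$. By \eqref{Eeps} and \eqref{Eosc}, $\Phi\le CL^2R$ on $D_x(3R)$. Testing $\Lcal\Phi$ with a cutoff function gives $\sum_{D_x(R)}t_i\le CL^2R$, and \ref{PLD}.i gives $t_i\le CL^2R/\Lambda$ for these holes. Therefore
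\begin{equation}\label{Eloc}
\sum_{p_i\in D_x(R)}\bar t_i^{\,2}\le\frac C\Lambda\min(L^4R^2,\epsilon)\le\frac C\Lambda L^{4/3}R^{2/3}\epsilon^{2/3}.
\end{equation}
The first bound implies $\int_{D_x(3R_1)}E\le CL^5R_1^2/\Lambda$. By \eqref{Eosc}, the oscillation of $\Phi$ on $D_x(3R_1)$ is $o(\epsilon)$.

\emph{Step 2: A family of curves crossing the circle.} Fix a small $y_1>0$, and let $b(y):=R_1^{1/2}|y|^{2/3}$. For $a\in[-1,1]$ and $R_1\le|y|\le2y_1$, let $\Gamma_a(y)$ be the point whose latitude and longitude exceed those of $x$ by $y$ and $a\,b(y)$ respectively. Note that $b(y)\le|y|$, $|b'|\le1$, and $\int(b')^2\le CR_1=o(\epsilon)$.

Averaging over $a$ amounts to integrating over the region swept out by the curves, with weight $O(1/b)$. Set $R:=R_1+\db_i(x)$. The $i$-th term of $E$ contributes at most $CL\bar t_i^{\,2}/b(R)$ from the part $|y|\ge R/4$, and at most $C\bar t_i^{\,2}/R$ from the rest. We sum over $O(L)$ dyadic values of $R$ and use \eqref{Eloc}. This gives
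$$
\avg_a\int_{\Gamma_a}E\le CL^4\Lambda^{-1}\epsilon^{1/6}\le CL^4\Lambda^{-1/6}\epsilon=o(\epsilon).
$$

\emph{Step 3: Integration along the curves.} Along them \ref{PLD}.ii gives
$$
|d\Phi|\le|d\ell|+\frac{|d\Phi|^2-|d\ell|^2}{2|d\ell|}\le|d\ell|+C|\Bcal(v-\ell^2)|+CE .
$$
By \ref{Lpolar} and the trace theorem, $\int_{\Gamma_a}|\Bcal(v-\ell^2)|\le Cy_1^{1/3}\eta$. For $y\in[y_1,2y_1]$ we integrate from $\Gamma_a(\pm R_1)$ to $\Gamma_a(\pm y)$ and add the results. The two integrals of $|d\ell|$ add up to $|\ell|(\Gamma_a(y))+|\ell|(\Gamma_a(-y))+o(\epsilon)$. With Step 1 we conclude that
$$
2\Phi(x)\ge\sum_\pm(\Phi-|\ell|)(\Gamma_a(\pm y))-Cy_1^{1/3}\eta-C\int_{\Gamma_a}E-o(\epsilon).
$$
We average over $y$ and $a$. By \ref{Lpolar}.i and the trace theorem, $2\Phi(x)\ge\eta\,(a_++a_--Cy_1^{1/3}-o(1))$. Since $y_1$ is arbitrary, \ref{Lpolar}.ii completes the proof.
\end{proof}

\section{Main results}

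\begin{theorem}[A circle and two polar clusters]\label{Texist}
Let $k_+,k_-\ge0$ be integers with $k:=k_++k_-\ge1$. For every large $m$ there is a minimal doubling $M$ of genus $m+k-1$ with the following properties. It has $m$ catenoidal bridges within $Cm^{-1/2}$ of the vertices of a regular $m$-gon on $\Cir$, and $k_\pm$ catenoidal bridges within $Cm^{-1/4}$ of $P_\pm$. Its area satisfies
$$
\Dcal(M)=\sqrt{km}+O(\log m).
$$
\end{theorem}

\begin{proof}
Apply \ref{Pglue} to the critical point in \ref{Pcrit}.
\end{proof}

When $k_\pm\le1$, the point $\zeta=0$ is critical by symmetry in the proof of \ref{Pcrit}, and the corresponding surface has all the symmetries of its configuration. For $k_+=k_-=1$ this recovers the existence statement of \cite[Theorem 7.3]{K}.

\begin{theorem}[The converse]\label{Tconverse}
Consider a sequence of minimal doublings $M$ of genus $\gamma\to\infty$ with
$$
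(\log\gamma)^{25}\le\Dcal(M)=o(\gamma).
$$
After suitable rotations, the number $k$ of holes in $\{|x_3|>\frac12\}$ is eventually positive, and the following hold.
\newline (i). $\Dcal(M)=(1+o(1))\sqrt{k\gamma}$.
\newline (ii). The holes become equidistributed along $\Cir$.
\newline (iii). Each neighborhood of $\Cir\cup\{P_+,P_-\}$ contains all but $o(k)$ of the holes. If $k$ is bounded, it eventually contains all of them.
\end{theorem}

\begin{proof}
By \ref{Larea}, $\Dcal=(2+o(1))\Lambda$ and \ref{Cseq} holds. Item (iii) and the positivity of $k$ are contained in \ref{Lpolar}.iii. By \ref{Lmin}, \ref{PLD}.i, and \eqref{Eeps}, every hole has
$$
t_i\ge(1-o(1))\frac\epsilon{4\Lambda}.
$$
Since $\sum t_i=2$, this gives $N\le(8+o(1))\Lambda/\epsilon$. The holes with $|x_3|\le\frac12$ have total weight $2-o(1)$, so the Cauchy--Schwarz inequality and \ref{Lpolar}.iii give the reverse inequality. Multiplying by $k=(\frac12+o(1))\Lambda\epsilon$ we obtain
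$$
kN=(4+o(1))\Lambda^2,
$$
which is (i). We have also shown that $t_i\ge(2-o(1))/N$ for all $i$, and hence $\sum|t_i-2/N|\to0$. Since $2\pi\sum t_i\delta_{p_i}\to\Lcal|x_3|$, (ii) follows.
\end{proof}

\begin{theorem}[The possible areas]\label{Tspectrum}
For each $\eta>0$ the following hold when $\gamma$ is large enough.
\newline (i). Every minimal doubling $M$ of genus $\gamma$ satisfies either $\Dcal(M)<(\log\gamma)^{25}$, or
\begin{equation}\label{Espec}
(1-\eta)\sqrt{k\gamma}\le\Dcal(M)\le(1+\eta)\sqrt{k\gamma}
\end{equation}
for some integer $k$ with $1\le k\le\gamma/4$.
\newline (ii). For every such integer $k$, some minimal doubling of genus $\gamma$ satisfies \eqref{Espec}.
\end{theorem}

\begin{proof}
It is enough to argue along subsequences. For (i) suppose that $\Dcal\ge(\log\gamma)^{25}$. If $\Dcal^2/\gamma$ is bounded, then \ref{Tconverse} applies. If it tends to infinity, we only need $\Dcal\le(\frac12+o(1))\gamma$, which follows from \ref{Larea} and \ref{Lstab}.

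For bounded $k$, (ii) follows from \ref{Texist}. For $k\to\infty$ we compute the areas of certain surfaces of \cite{KKMS}. Let $N=\gamma+1$. It is enough to find doublings with $\Dcal=(2+o(1))\Lambda_*$, for any prescribed $\Lambda_*$ with $\Lambda_*^2/N\to\infty$ and $\liminf N/\Lambda_*>4$.

\emph{Step 1: A model for the height.} Define $\sigma\in(0,1)$, $a$, and $b$ by
$$
a:=1-\sigma^2,\qquad b:=\sigma+a\artanh\sigma,\qquad N/\Lambda_*=4(1-\sigma)+2b/a .
$$
Then $\sigma$ is bounded away from $0$, and $a$ is comparable to $\Lambda_*/N$. Let $f:=a\phie+b|x_3|$ where $|x_3|\le\sigma$, and $f:=1$ on the two remaining caps. This function is $C^1$ away from $\Cir$, and it satisfies
$$
a\le f\le1,\qquad\Lcal f=2b\,ds|_{\Cir}+2\cdot1_{\{|x_3|\ge\sigma\}}.
$$
Write $N=m+n$, where $n=4(1-\sigma)\Lambda_*+O(1)$ is a multiple of $4$. Then $n\to\infty$ and $m=2\Lambda_*b/a+O(1)$.

Place $m$ equally spaced points on $\Cir$, with weights $2b/m$. Place $n$ points in the caps, with weights $4(1-\sigma)/n$, forming a set invariant under $x\mapsto-x$ and under reflection through $\Cir$. We choose the latter so that, after each cap is rescaled to unit size, they become equidistributed and are at least $c/\sqrt n$ apart. Call the points $p_i'$ and the weights $t_i'$. Then $t_i'=(1+o(1))f(p_i')/\Lambda_*$ and $\sum t_i'p_i'=0$.

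The function $\phi':=\sum t_i'G(\cdot,p_i')$ is a Jacobi field away from the points, and it is a Riemann sum for $f$. Apart from the term of the nearest point, the error is $O(a\log N/\Lambda_*)$ for the circle and $o(1-\sigma)$ for the caps. The nearest point contributes $o(f)$ as long as its distance exceeds $N^{-2}$. It follows that $\phi'>0$ on the closure of
$$
\Omega':=\Sph^2\setminus\bigcup_iD_{p_i'}(e^{-\Lambda'}),\qquad\text{for some }\Lambda'=(1-o(1))\Lambda_* .
$$
Hence the first Dirichlet eigenvalue of $\Omega'$ is at least $2$.

\emph{Step 2: The lower bound for $\Dcal$.} Consider the double of $\Omega'$, with the group generated by its doubling involution and the reflection through $\Cir$. By \cite[Theorem 8.7 and Lemma 5.35]{KKMS} (see also \cite[Theorem 1.1 and Lemma 2.1]{KMS}), it embeds equivariantly as a minimal doubling $M$. The area $|M|$ is the supremum of $\min(\lambda_1^D,\lambda_1^N)\cdot\mathrm{Area}$ over invariant metrics on $\Omega'$, where $\lambda_1^D$ and $\lambda_1^N$ are the first nonzero Dirichlet and Neumann eigenvalues.

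By \cite[Proposition 3.1]{KMS}, the round metric satisfies $\lambda_1^N|\Omega'|\ge8\pi-C|\Sph^2\setminus\Omega'|$, because the discs have small total area and remain disjoint when their radii are doubled. With Step 1 we get $8\pi-|M|\le CNe^{-2\Lambda'}$, that is, $\Dcal(M)\ge(2-o(1))\Lambda_*$.

\emph{Step 3: The upper bound for $\Dcal$.} By equivariance $m$ of the holes of $M$ meet one great circle, which we take to be $\Cir$. Hence $\sum f(p_i)^2\le(1+o(1))(ma^2+n)$. On the other hand
$$
\int2f^2-|df|^2=4\pi ab+8\pi(1-\sigma)=\frac{2\pi+o(1)}{\Lambda_*}\,(ma^2+n).
$$
Now \ref{Lstab} gives $\Lambda\le(1+o(1))\Lambda_*$, and \ref{Larea} completes the proof.
\end{proof}

\begin{corollary}
Over all sequences of minimal doublings with $\gamma\to\infty$, the limit points of $\Dcal^2/\gamma$ are exactly $0,1,2,\dots,\infty$, and those of $\Dcal/\gamma$ form the interval $[0,\frac12]$.
\end{corollary}

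\begin{proof}
The surfaces of Scherk type have deficit at least $c/\gamma$ \cite[Theorem 1.5]{KMS}, so they give the limit $0$. The rest follows from \ref{Tspectrum}.
\end{proof}

\end{document}
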